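# Deformation equivalent complex structures with inequivalent Kähler forms, and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every complex dimension ≥ 6 we construct projective manifolds that are deformation equivalent, although their Kähler forms are not related by any diffeomorphism and symplectic deformation. One deformation class can contain arbitrarily many symplectic types. As an application, we obtain projective manifolds that deform to real projective manifolds, while their Kähler form ω is not equivalent to −ω.

## 1. Introduction

We use the definitions of Kharlamov and Kulikov [KK]. *Deformation equivalence* of compact complex manifolds is generated by proper holomorphic submersions over a disc. A *real structure* is an antiholomorphic involution. Two symplectic forms are *equivalent* if, after a diffeomorphism, they can be joined by a path of symplectic forms. The Kähler forms of a complex manifold form a convex set, so a Kähler manifold has a well defined *symplectic type*.

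A Kähler manifold therefore has a deformation type, a symplectic type and a diffeomorphism type. For curves and surfaces they are ordered:

Def ⇒ Symp ⇒ Dif.

Much work has gone into the converse implications. Ruan [R] found diffeomorphic threefolds of different symplectic types, and the rigid surfaces of [KK] have ω inequivalent to −ω. Manetti's surfaces [Ma] are symplectomorphic, by Catanese [Ca], without being deformation equivalent. The same is now known for Horikawa surfaces [AAK].

This paper concerns the first implication itself. *Do deformation equivalent Kähler manifolds always have the same symplectic type?*

They do if all the intermediate manifolds are Kähler, which is automatic for surfaces. In higher dimension a limit of projective manifolds can be non-Kähler, as Hironaka [H] showed; see also [Ba] and, for trivial canonical class, [L]. In those examples a path in the disc can go around the non-Kähler fibre, so the symplectic type does not change. We show that in general it does change.

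**Theorem 1.1.** *Let $n\ge6$. For every sufficiently large prime $k$ there are $n$-dimensional projective manifolds of general type $X_\eta$, $\eta\in(\mathbb Z/k)^2$, such that:*

1. *all the $X_\eta$ are deformation equivalent, and $X_0$ has a real structure;*
2. *$X_\eta$ and $X_{\eta'}$ have the same symplectic type if and only if $\eta'=\pm\eta$;*
3. *for $(k-1)^2$ values of $\eta$, the Kähler form $\omega$ of $X_\eta$ is not equivalent to $-\omega$.*

To our knowledge these are the first counterexamples to Def ⇒ Symp. They also bear on the main question of [KK], whether a given manifold can be deformed to a real one. For the manifolds in (3) the answer is yes in the analytic category and no in the Kähler category.

The examples are iterated blow-ups, constructed in Section 2 with Hironaka's device of blowing up in different orders on different open sets. In Section 3 we distinguish them by a linking invariant of two of the centres. A complex deformation can move one of these centres inside the other and out again. A symplectic deformation cannot change their linking, because this would require a holomorphic sphere of negative area. The invariant is modelled on Johnson's homomorphism [J]. The idea of restricting the cohomology of a family by means of its quantum product goes back to Seidel [Se].

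**Remarks.** Dimensions 3, 4 and 5 remain open, as does the case of minimal models. All our intermediate manifolds are Moishezon. We do not answer the question of [KK] about non-Moishezon structures on products of rigid surfaces.

## 2. Principal examples

Fix $n\ge 6$ and put $q=2n+1$. Let $k>q$ be a prime and put $m=k^2$.

**The ambient space.** Let $E=\mathbb C/\mathbb Z[\sqrt{-2}]$. Denote by $\iota$ and $\mu$ multiplication by $-1$ and by $k$. We write $\hat E=\operatorname{Pic}^0E$ additively, so that $\ker\mu^*=\hat E[k]\cong(\mathbb Z/k)^2$.

Let $\chi_1,\chi_2$ be nontrivial characters of $E[k]$ that kill $\sqrt{-2}/k$ and $1/k$ respectively. Let $V=(E\times\mathbb C^4)/E[k]$ be the flat bundle on $E/E[k]=E$ with characters $\chi_1^{\pm1},\chi_2^{\pm1}$, and let $U=\mathcal O_E(3\cdot0)^{\oplus5}$. Form the bundles of one-dimensional quotients
$$P_0=\mathbb P(V)\subset P=\mathbb P(V\oplus U),$$
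of dimensions 4 and 9, and put $\xi=c_1(\mathcal O_P(1))$.

The image of $E\times\{(1:1:1:1)\}$ is a smooth curve $T\subset P_0$. Its projection to $E$ is $\mu$, and $\xi\cdot T=0$. Hence $[T]$ is divisible by $k^2$ in $H_2(P;\mathbb Z)$.

Put $Q=E^q$, $W=P\times Q$ and $r=\dim W-n$. Let $\Theta$ be the pull-back to $W$ of $\mathcal O_E(3\cdot 0)^{\boxtimes(q+1)}$, and let $L=\xi+\Theta$, which is very ample. Both $\iota$ and complex conjugation lift to $W$ and preserve these data.

The ring $H^*(W;\mathbb Z)$, with its classes $\xi$ and $\Theta$, does not depend on $k$. It is torsion free and is generated by $H^1$ and $\xi$. The pairings
$$\int_W aa'\,\Theta^{n-1}L^r\ \text{ on }H^1(W),\qquad \int_W xx'\,L^{n+r-4}\ \text{ on }H^4(W)\tag{1}$$
are nondegenerate, by positivity and by the hard Lefschetz theorem respectively. *We take $k$ prime to both determinants.*

**The moving divisor.** For $\eta\in\hat E[k]$ let $\Sigma_\eta=|\mathcal O_P(m)\otimes\eta|$. Let $\Sigma$ be the set of divisors that contain $P_0$ and belong to $|\mathcal O_P(m)\otimes\eta|$ for some $\eta\in\hat E$.

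The direct image of $I_{P_0}(m)$ on $E$ is a sum of line bundles of degree ≥ 3. So $\Sigma$ is a projective bundle over $\hat E$, and it meets each $\Sigma_\eta$ in a fibre. Every one of these divisors either contains $T$ or is disjoint from it.

**The centres.** Let $Z$ be the surface cut on $T\times Q$ by $q-1$ general members of $|L|$. Take $d$ large and prime to $k$. By a *hypersurface through $Z$* we mean a general member of $|I_Z(dL)|$. Define:

- $Y\subset W$, the $n$-fold cut by $r$ hypersurfaces through $Z$;
- $H'\subset Y$, the divisor cut by one more;
- $F\subset Y$, the threefold cut by $n-5$ further hypersurfaces through $Z$ and two general members of $|L|$;
- $B\subset F$, the surface cut by another hypersurface through $Z$;
- $M$, the curve cut on $F\cap H'$ by a general member of $|L|$.

To limit the symmetries we add curves $S_1,\dots,S_s$. The curve $S_i$ is cut on $Y$ by $n-2$ general members of $|L|$ and a general member of a very ample system $|N_i|$ on $W$. It defines an alternating form $b_i(a,a')=\int_{S_i}aa'$ on $H^1(W)$.

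Two submanifolds of $Y$ whose dimensions add up to less than $n$ *cross* at a common point if their tangent spaces there meet only in 0. We keep the letter $H$ for the preimage in $Y$ of a divisor $H\subset P$. Call $H$ *admissible* if:

- $H$ is smooth along $H'$ and transversal to it, so that $A=H\cap H'$ is smooth of codimension 2;
- $A$ is transversal to $B$, and $H$ is transversal to $M$;
- $A$ misses $B\cap M$ and all the $S_i$.

This is a Zariski open condition. Since $M\subset H'$, the curve $M$ crosses $A$ at the points of the nonempty set $M\cap H$.

**Lemma 2.1.** *There are line bundles $N_i$, invariant under $\iota$ and permuted by conjugation, such that the following hold for general equations.*

(a) *The varieties $Y,H',Z,B,M,S_i$ are smooth and connected, and $Y\to E\times Q$ is finite. The only intersections among $Z,B,M,S_i$ are $Z\cap B$ and $B\cap M$. Both are nonempty sets of crossings.*

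(b) *For each $\eta\in\hat E[k]$ there is an admissible divisor in $\Sigma_\eta\cap\Sigma$, and an admissible divisor in $\Sigma_\eta$ disjoint from $T$.*

(c) *Suppose that an automorphism of $H^1(W;\mathbb Z)$ permutes the forms $b_i$, and that the permutation preserves the numbers $K_Y\cdot S_i$. Then the automorphism is $\pm1$ and the permutation is trivial.*

The proof is in the Appendix. Note that $K_Y=K_W+rdL$ is ample and that $Y$ contains no rational curves. By the Lefschetz theorem, $Y$ has the same fundamental group as $W$ and the same homology in degrees below $n$.

For admissible $H$ we define a modification $\pi:X_H\to Y$. First blow up all the $S_i$. Then proceed on two open sets.

*Over $Y\setminus Z$*, blow up $B$, then the strict transform of $M$, then that of $A$.

*Over $Y\setminus M$*, first blow up $A$. Since $A$ is a divisor in $H'$, the strict transform of $H'$ is isomorphic to $H'$, and so contains a copy $Z'$ of $Z$. The preimage $B'$ of $B$ is smooth by transversality, and it crosses $Z'$ over $Z\cap B$. Blow up $Z'$, then the strict transform of $B'$.

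Over $Y\setminus(Z\cup M)$ both procedures blow up the transversal submanifolds $A$ and $B$, for which the order does not matter. They therefore glue to a compact complex manifold $X_H$.

Let $D_Z,D_B,D_M,D_A,D_i$ be the classes of the total transforms of the exceptional divisors. They give *markings*
$$H^1(X_H)=H^1(W),\qquad H^2(X_H)=H^2(W)\oplus\langle D_Z,D_B,D_M,D_A,D_i\rangle .$$
Let $\ell_Z,\ell_B,\dots$ be the homology classes orthogonal to $H^2(W)$ and dual to $-D_Z,-D_B,\dots$.

**Proposition 2.2.** *The manifolds $X_H$ form smooth proper holomorphic families over the admissible parts of $\Sigma$ and of each $\Sigma_\eta$. They are all deformation equivalent. If $H\cap T=\varnothing$, then $X_H$ is projective.*

*Proof.* Perform the construction on the product of $Y$ with the parameter space. By admissibility, the centres are smooth over this space and the crossing loci are étale over it. This includes $Z'$, which is a constant subfamily of the constant family $H'$. So every blow-up is smooth over the parameter space and commutes with passage to the fibres.

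By Lemma 2.1(b), the union of the admissible parts is connected. This gives the deformation equivalence.

If $H\cap T=\varnothing$, then $A\cap Z=\varnothing$. In that case $X_H$ is the global blow-up of $Y$ in the order $S_i,Z,B,M,A$. ∎

If $H\supset T$, then $X_H$ is not Kähler, since it contains curves in the four classes
$$\ell_Z-\ell_B,\qquad \ell_B-\ell_M,\qquad \ell_M-\ell_A,\qquad \ell_A-\ell_Z,$$
whose sum is zero. The centres $B$ and $M$ are there to produce the first three of these curves.

We write $X_\eta$ for $X_H$ when $H\in\Sigma_\eta$ is admissible and disjoint from $T$.

**Proposition 2.3.** *Up to deformation through marked projective manifolds, $X_\eta$ depends only on $\eta$. For suitable choices of equations:*

- *$\iota$ gives an isomorphism $X_\eta\to X_{-\eta}$, acting by $-1$ on $H^1$ and by $1$ on $H^2$;*
- *the complex conjugate of $X_\eta$ is $X_{\bar\eta}$;*
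- *$X_0$ has a real structure.*

*Proof.* For large $d$, the spaces $H^0(I_Z(dL))$ form a vector bundle over the space of equations of smooth surfaces $Z$. So the possible choices of all the equations, including that of $H$, form a Zariski open set in a vector bundle over an open subset of an affine space. This set is connected.

The maps $\iota$ and conjugation take choices for $\eta$ to choices for $-\eta$ and for $\bar\eta$. For $\eta=0$ the bundle is defined over $\mathbb R$, and its real points are Zariski dense. ∎

This proves Theorem 1.1(1) and the "if" part of (2).

## 3. Symplectic types

In this section $X=X_\eta$. A tilde denotes pull-back by $\mu:E\to E$, so $\tilde X\to X$ is an unramified covering of degree $k^2$. Classes pulled back from $X$ keep their names.

The centres $\tilde B,\tilde M,\tilde A,\tilde S_i$ are connected, being cut by ample divisors on $\tilde W$ or on $\tilde H\times Q$. The surface $\tilde Z$ is disconnected, and on $\tilde X$ there is one class $\ell_Z$ for each of its components.

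We begin with the rational curves.

**Lemma 3.1.** *On $X$ and on $\tilde X$, the class of any rational curve is a nonnegative integral combination of the linearly independent classes*
$$\ell_Z-\ell_B,\qquad\ell_B-\ell_M,\qquad\ell_M-\ell_A,\qquad\ell_A,\qquad\ell_i.\tag{2}$$
*Each class in* (2) *has a nonzero genus zero Gromov–Witten invariant. Consequently, every symplectic form $\omega$ that can be deformed to a Kähler form satisfies*
$$\omega(\ell_Z)>\omega(\ell_A)>0.\tag{3}$$

*Proof.* Rational curves lie in the fibres of $\pi$, and no point of $Y$ lies on three centres. Away from the crossings, a fibre is a projective space or a product of two.

Consider a crossing of centres $C$ and $C'$, of dimensions $u$ and $v$, where $C$ is blown up first. In local coordinates, $C=\{y=z=0\}$ and $C'=\{x=z=0\}$. The bundle $\mathcal O(-D_C)$ is generated by the functions $y_j,z_l$, and $\mathcal O(-D_C-D_{C'})$ is generated by the functions $z_l,x_iy_j$. So every curve in the fibre is a nonnegative combination of $\ell_C-\ell_{C'}$ and $\ell_{C'}$. This proves the first assertion. In particular, the classes (2) are indecomposable.

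The map $(z_l:x_iy_j)$ contracts exactly the curves whose class is a multiple of $\ell_C-\ell_{C'}$. They sweep out the blow-up of $\mathbb P^{n-u-1}$ along $\mathbb P^{v-1}$, which is a $\mathbb P^v$-bundle over $\mathbb P^{n-u-v-1}$. On a line in one of the $\mathbb P^v$, the normal bundle of this locus is $\mathcal O(-1)^{u+1}$. So these lines are unobstructed. The curves in the classes $\ell_A$ and $\ell_i$ are the lines in the fibres of $D_A$ and $D_i$, and they are unobstructed too.

Thus each moduli space is smooth, compact, nonempty and of the expected dimension. The invariant whose insertions are all the square of an ample class is then positive. So $\omega$ is positive on the classes (2), which gives (3). ∎

**Lemma 3.2.** *Let $\varphi:X_\eta\to X_{\eta'}$ be a diffeomorphism that matches the symplectic deformation classes of the Kähler forms. In the markings, $\varphi^*$ is $\pm1$ on $H^1$ and the identity on $H^2$.*

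*Proof.* The map $\varphi$ preserves $c_1$ and the Gromov–Witten invariants. By Lemma 3.1 it permutes the classes (2). The values of $c_1$ on them are $0,-1,n-3,1,n-2$. So $\varphi$ fixes the first four classes and permutes the $\ell_i$.

It therefore preserves their annihilator $H^2(W)$. It also preserves the span of the exceptional classes, which by hard Lefschetz is the annihilator of the products of $n-1$ classes from $H^2(W)$. Hence it fixes $D_Z,D_B,D_M,D_A$ and $K_Y$, and it permutes the $D_i$.

For $x\in H^2(W)$ we have $\int_XD_i^{n-1}x=(-1)^n\int_{S_i}x$. So Lemma 2.1(c) applies: $\varphi^*=\pm1$ on $H^1$, and each $D_i$ is fixed. Finally, $H^2(W;\mathbb Q)$ is spanned by $\Lambda^2H^1$ and $K_Y$. ∎

**The linking invariant.** Put $h=m\xi$ and $h'=dL$; these are the classes of $H$ and $H'$. Choose integral polynomials $c_j$ in $H^2(W)$ that restrict to $c_j(N_{Z/Y})$. They exist because $Y$ and $Z$ are complete intersections in $W$ and in the torus $T\times Q$. Put
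$$R=\sum_{j=0}^2(-1)^{n-3-j}c_jD_Z^{\,n-2-j}.$$
Since $n\ge6$, the polynomial $R$ is divisible by $D_Z^2$. For $\alpha\in H^1(E;\mathbb Z)$, the following hold in $H^*(X;\mathbb Z)$:
$$D_AD_Z=0,\qquad R=\pi^*[Z],\qquad \alpha D_A(h+h'-D_A)=\alpha hh'.\tag{4}$$
The first holds because $A\cap Z=\varnothing$. The second is the usual formula for the blow-up of $Z$. For the third, the equations of $H$ and $H'$ give sections of the bundles with classes $h-D_A$ and $h'-D_A$. Their common zeros lie over the finite set $A\cap M$, near whose preimage $\alpha$ vanishes. So $\alpha(h-D_A)(h'-D_A)=0$.

Let $\mathcal T$ be the group of orientation preserving diffeomorphisms of $X$ that act trivially on $H^1$ and $H^2$. Let $\mathcal X\to S^1$ be the mapping torus of some $\psi\in\mathcal T$, and let $\varepsilon$ be the generator of $H^1(S^1)$. Classes of degree 1 and 2 lift from $X$ to $\mathcal X$, uniquely up to multiples of $\varepsilon$. We shall use repeatedly the following fact.

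(∗) *The product of two classes on $\mathcal X$ that vanish on the fibre is zero.*

Indeed, the two classes can be supported near two different fibres.

By the nondegeneracy of the first pairing in (1), there is a unique rational lift $D_A^\natural$ of $D_A$ such that
$$\int_{\mathcal X}D_A^\natural\, a\,\Theta^{n-1}=0\quad\text{for all }a\in H^1(\mathcal X).\tag{5}$$
Here $\Theta$ is lifted as a polynomial in classes of degree 1. Define
$$\lambda_\alpha(\psi)=\int_{\mathcal X}D_A^\natural\,(h+h')\,R\,\alpha\ \in\mathbb Q ,$$
where $R$ is evaluated on lifts of its variables.

The other lifts do not matter, because $D_AD_Z=0$ on the fibre and $D_Z^2$ divides $R$. All the classes, including $D_A^\natural$, extend over a bundle on a pair of pants with monodromy in $\mathcal T$. So $\lambda_\alpha$ is a homomorphism.

The same formula defines a homomorphism $\tilde\lambda_\alpha$ on the group $\tilde{\mathcal T}$ of orientation preserving diffeomorphisms of $\tilde X$ that fix $H^1(\tilde X)$ and the classes pulled back from $H^2(X)$. Since $\pi_1(X)$ is free abelian, each $\psi\in\mathcal T$ has a lift $\tilde\psi\in\tilde{\mathcal T}$, and
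$$\tilde\lambda_\alpha(\tilde\psi)=k^2\lambda_\alpha(\psi).\tag{6}$$

We now evaluate $\lambda_\alpha$ on arbitrary diffeomorphisms, on monodromies of complex families, and on symplectic equivalences. Let $\mathbb Z_{(k)}$ be the ring of fractions with denominator prime to $k$.

**Lemma 3.3.** *For every $\psi\in\mathcal T$, we have $\lambda_\alpha(\psi)\in k^2\mathbb Z_{(k)}$.*

*Proof.* Use coefficients in $\mathbb Z_{(k)}$. Since $[T]$ is divisible by $k^2$, so is $[Z]$ in $H_4(Y)=H_4(W)$. Write $[Z]=k^2\zeta$. The second pairing in (1) is perfect and $d$ is a unit, so $\zeta\in L^{n-4}H^4(W)$. Thus $\zeta$ is a polynomial in classes of degree ≤ 2, and it lifts to $\mathcal X$.

Choose an integral lift of $D_A$. By (4), and because $h=k^2\xi$, each of the classes $R$ and $\alpha D_A(h+h'-D_A)$ on $\mathcal X$ is the sum of a multiple of $k^2$ and a class vanishing on the fibre. By (∗), their product is a multiple of $k^2$. Also by (∗), $(D_AD_Z)^2=0$, and so $D_A^2R=0$. Hence
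$$\int_{\mathcal X}D_A(h+h')R\alpha\in k^2\mathbb Z_{(k)}.$$

The first pairing in (1) is perfect, so $D_A^\natural=D_A+\varepsilon a$ with $a\in H^1(X;\mathbb Z_{(k)})$. Passing to $D_A^\natural$ changes the integral by $\pm k^2\int_Xa(h+h')\zeta\alpha$. ∎

The construction of Section 2 applies equally to admissible divisors in $\tilde P$. By a *loop* of admissible divisors we mean a closed chain of paths in $\Sigma$ and in the $\Sigma_\eta$. In $\tilde P$ we allow pull-backs of such paths, and paths in $|\mathcal O_{\tilde P}(m)|$.

**Lemma 3.4.** *Let $H_t\in|\mathcal O_P(m)\otimes\eta_t|$ be a loop of admissible divisors, based at one disjoint from $T$. Let $w\in H^1(E;\mathbb Z)=\pi_1(\hat E)$ be the class of the loop $\eta_t$. Then the monodromy $\theta$ of the family $X_{H_t}$ satisfies*
$$\lambda_\alpha(\theta)=\pm\int_Zw\,\alpha\,h'.$$
*The same holds for loops in $\tilde P$, with $\tilde\lambda_\alpha$ and $\tilde Z$.*

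*Proof.* The total space of the family maps to $Y\times S^1$. We lift classes from $Y$ by this map, and exceptional classes by the exceptional divisors of the family. The lift of $D_A$ is supported over a subset of $Y\times S^1$ of real dimension $2n-3$. So it satisfies (5), and it is $D_A^\natural$.

The class $R$ is supported over $Z$, so we may compute over $Y\setminus M$. Integration along the fibres of the blow-up of $Z'$ gives
$$\lambda_\alpha(\theta)=\pm\int_{Z'\times S^1}D_A(h+h')\alpha .$$

In the blow-up of $A$, the strict transform of $H_t$ misses that of $H'$, and hence misses $Z'$. So on $Z'\times S^1$ the class $D_A$ equals the first Chern class of the family of bundles $\mathcal O(H_t)$. This class is $h\pm\varepsilon w$. It remains to note that $h|_Z=0$. ∎

**Gromov–Witten invariants of a family.** Let $\mathcal X\to S^1$ be a smooth bundle with closed fibre $X$ and with monodromy trivial on $H_2(X)$. Suppose that the fibres carry a smooth family of symplectic forms $\omega_t$, and choose compatible almost complex structures. The virtual count of spheres of class $\beta$ in the fibres defines graded symmetric invariants, and products on $H^*(\mathcal X;\mathbb Q)$ of degree $-2c_1(\beta)$:
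$$\langle x,y,z\rangle_\beta=\int_{\mathcal X}(x*_\beta y)\,z .$$
They satisfy the usual axioms.

- **(G1)** $*_0$ is the cup product. If $\omega_t(\beta)<0$ for all $t$, then $*_\beta=0$.
- **(G2)** Restriction to a fibre takes $*_\beta$ to the corresponding product of the fibre.
- **(G3)** For $\beta\ne0$, the invariant $\langle x,y,z\rangle_\beta$ vanishes if $z\in H^1$, or if $z\in H^2$ and $z\cdot\beta=0$.
- **(G4)** The sum $\sum_{\beta_1+\beta_2=\beta}\int_{\mathcal X}(x*_{\beta_1}y)(z*_{\beta_2}u)$ is finite and graded symmetric in $x,y,z,u$.

See [FO] and [LT] for the virtual class, [LO] for families, and [Bu] for families in which $[\omega_t]$ varies, as it may here. The class $[\omega_t]$ enters these constructions only through the area bound in Gromov's compactness theorem, and $\max_t\omega_t(\beta)$ is such a bound. Equivalently, these are the ordinary invariants of the closed almost complex manifold $\mathcal X\times S^1$, whose holomorphic spheres lie in the fibres over the torus.

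For $a\in H^1$, axioms (G3) and (G4) give $\langle x,y,az\rangle_\beta=\pm\langle ax,y,z\rangle_\beta$. By induction,
$$\langle x,y,a_1\cdots a_p\rangle_\beta=0\qquad(\beta\neq0,\ a_j\in H^1).\tag{7}$$

**Proposition 3.5.** *If an element of $\mathcal T$ preserves the symplectic deformation class of the Kähler forms, then $\lambda_\alpha$ vanishes on it. The same holds for $\tilde{\mathcal T}$ and $\tilde\lambda_\alpha$.*

*Proof.* The argument is the same in both cases. The diffeomorphism fixes the classes pulled back from $H^2(W)$ and permutes the classes (2). As in Lemma 3.2, it then has finite order on $H_2$. Since $\lambda_\alpha$ is a homomorphism to $\mathbb Q$, we may pass to a power that acts trivially on $H_2$.

The mapping torus $\mathcal X$ carries fibrewise symplectic forms $\omega_t$, all of which satisfy (3). By (G2), the restriction of a product to the fibre can be computed with the integrable complex structure. For that structure every stable map of genus zero lies over a single point of $Y$ (or of $\tilde Y$).

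Put $\delta=D_A*_{\ell_A}D_A\in H^2(\mathcal X)$. The curves of class $\ell_A$ are unobstructed, they sweep out $D_A$ once, and $D_A\cdot\ell_A=-1$. So $\delta$ restricts to $D_A$. By (7) it satisfies (5). Therefore $\delta=D_A^\natural$.

Write $R=D_ZR'$ and put $x=(h+h')R'\alpha$. This class is divisible by $\alpha D_Z$. By (G4),
$$\sum_{\beta_1+\beta_2=\ell_A}\int(D_A*_{\beta_1}D_A)(x*_{\beta_2}D_Z)=\sum_{\beta_1+\beta_2=\ell_A}\int(D_A*_{\beta_1}x)(D_A*_{\beta_2}D_Z).\tag{8}$$

On the fibre, $D_A$ is supported over $A$, while $x$ and $D_Z$ are supported over $Z$. No stable map meets both supports. So both factors of each term on the right vanish on the fibre. By (∗), the right side is zero.

On the left, the term with $\beta_2=0$ is $\int\delta\,xD_Z$, which is the value of $\lambda_\alpha$. We show that every term with $\beta_2\ne0$ vanishes.

By (G3) we may assume that $D_Z\cdot\beta_2\neq0$. Then $D_Z\cdot\beta_1\ne0$, because $D_Z\cdot\ell_A=0$. So stable maps of class $\beta_1$ lie over $Z$, and $D_A*_{\beta_1}D_A$ vanishes on the fibre. There are two cases.

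*Suppose $\beta_2$ is not a positive multiple of a class $\ell_Z$.* Then stable maps of class $\beta_2$ lie over the finite set $Z\cap B$, near whose preimage $\alpha$ vanishes. So $x*_{\beta_2}D_Z$ also vanishes on the fibre, and the term is zero by (∗).

*Suppose $\beta_2=j\ell_Z$ with $j\ge1$.* Then by (3),
$$\omega_t(\beta_1)=\omega_t(\ell_A)-j\,\omega_t(\ell_Z)<0\quad\text{for all }t,$$
and the term is zero by (G1).

So (8) says that $\lambda_\alpha$ vanishes. ∎

**Proposition 3.6.** *If $X_\eta$ and $X_{\eta'}$ have the same symplectic type, then $\eta'=\pm\eta$.*

*Proof.* By Proposition 2.3 we may build both manifolds from the same $Y,H',Z,B,M,S_i$, using divisors $H_0$ and $H_1$. Let $\varphi:X_\eta\to X_{\eta'}$ match the symplectic deformation classes. By Lemma 3.2 and Proposition 2.3, after replacing $\eta'$ by $-\eta'$ if necessary, we may assume that $\varphi$ preserves the markings. Suppose that $\eta'\ne\eta$.

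Join $H_0$ to $H_1$ by a path of admissible divisors that runs through $\Sigma_\eta$, $\Sigma$ and $\Sigma_{\eta'}$. Let $f:X_\eta\to X_{\eta'}$ be the transport along this path, and put $\psi=\varphi^{-1}f\in\mathcal T$.

The corresponding path in $\hat E=H^1(E;\mathbb R)/H^1(E;\mathbb Z)$ has some displacement $w_0$. The class $kw_0$ is integral and is not divisible by $k$. Choose $\alpha$ so that $\int_Ekw_0\,\alpha$ is prime to $k$.

Since $\mu^*\eta=\mu^*\eta'=0$, the divisors $\tilde H_0$ and $\tilde H_1$ lie in the same linear system $|\mathcal O_{\tilde P}(m)|$. Its admissible members disjoint from $\tilde T$ form a connected set, which parametrizes projective manifolds. Transport along a path in this set gives a diffeomorphism $g:\tilde X_{\eta'}\to\tilde X_\eta$ that matches the symplectic deformation classes.

By Proposition 3.5, $\tilde\lambda_\alpha(g\tilde\varphi)=0$. As $g\tilde f=(g\tilde\varphi)\tilde\psi$, formula (6) gives
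$$\tilde\lambda_\alpha(g\tilde f)=k^2\lambda_\alpha(\psi).$$
On the other hand, $g\tilde f$ is the monodromy of a loop in $\tilde P$ with $w=\mu^*w_0$. By Lemma 3.4,
$$\tilde\lambda_\alpha(g\tilde f)=\pm k^2\int_Zw_0\,\alpha\,h'.$$
Therefore
$$\lambda_\alpha(\psi)=\pm\int_Zw_0\,\alpha\,h'=\pm\,d\cdot 3^qq!\cdot k\int_Ekw_0\,\alpha .$$
This integer is divisible by $k$ exactly once, which contradicts Lemma 3.3. ∎

This completes the proof of Theorem 1.1(2).

## 4. Applications

**A. Real structures and reverse symplectic forms.** Conjugation acts on $\hat E[k]$ with eigenvalues $1$ and $-1$. So $\bar\eta\neq\pm\eta$ for exactly $(k-1)^2$ values of $\eta$.

If $\omega$ is a Kähler form on $X_\eta$, then $-\omega$ is a Kähler form on the conjugate manifold, which is $X_{\bar\eta}$. Theorem 1.1(3) now follows from Proposition 3.6.

**Corollary 4.1.** *In every dimension $n\ge6$ there is a projective manifold that is deformation equivalent to a real projective manifold, but cannot be deformed through Kähler manifolds to any manifold with an antiholomorphic automorphism.*

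*Proof.* Take $X_\eta$ with $\bar\eta\ne\pm\eta$. It deforms to $X_0$. Kähler deformations preserve the symplectic type, and an antiholomorphic automorphism would make $\omega$ equivalent to $-\omega$. ∎

In [KK], the forms $\omega$ and $-\omega$ are inequivalent because no homeomorphism reverses the canonical class. That obstruction vanishes here. Indeed, $X_\eta$ is deformation equivalent to its conjugate, so after a diffeomorphism $J$ and $-J$ are joined by a path of integrable structures.

**B. Non-connected Kähler loci.** Counting the pairs $\pm\eta$ gives the following.

**Corollary 4.2.** *The deformation class of $X_0$ contains at least $(k^2+1)/2$ symplectic types. It therefore contains at least that many classes of projective manifolds that cannot be joined to one another by Kähler deformations.* ∎

**C. Monodromy.** The monodromy of a Kähler family preserves the symplectic deformation class. For Moishezon families this fails.

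**Corollary 4.3.** *The smooth manifold underlying $X_0$ carries infinitely many cohomologous symplectic forms, no two of them joined by a path of symplectic forms, that are Kähler for complex structures in a single path component of the space of complex structures.*

*Proof.* The admissible part of $\Sigma$ is Zariski open in a projective bundle over $\hat E$, so its fundamental group surjects onto $\pi_1(\hat E)$. Hence there is a loop as in Lemma 3.4 with $w\ne0$. Its monodromy $\theta$ has $\lambda_\alpha(\theta)\ne0$ for some $\alpha$.

By Proposition 3.5, the forms $(\theta^j)^*\omega$, $j\in\mathbb Z$, lie in distinct path components. They are cohomologous because $\theta\in\mathcal T$. The family itself joins the complex structures $(\theta^j)^*J$. ∎

## Appendix. General position

We prove Lemma 2.1. Take $d$ so large that $I_Z((d-1)L)$ is globally generated. Then $|I_Z(dL)|$ separates points and tangent vectors outside $Z$, and the differentials of its sections generate the twisted conormal bundle of $Z$. Outside $Z$, all smoothness and transversality statements follow from Bertini's theorem.

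**The divisors $H$.** The sheaf $I_{P_0}(m)\otimes\eta$ is a quotient of $\mathcal O_P(m-1)\otimes U\otimes\eta$, so it is globally generated. Since $\operatorname{codim}P_0>\dim P_0$, a general member of $\Sigma\cap\Sigma_\eta$ is smooth.

The four coordinates of $V$ vanish nowhere on $T$. Since $k$ is odd and $m\ge2k$, every character of $E[k]$ occurs among their monomials of degree $m$. So a general member of $\Sigma_\eta$ is smooth and disjoint from $T$.

For each $\eta\in\hat E[k]$, fix one smooth divisor of each kind before choosing the remaining equations. Those disjoint from $T$ are then admissible by Bertini's theorem.

**Transversality along $Z$.** Let $H\supset T$ be one of the fixed divisors. The conormal bundle of $Z$ in $H\times Q$ has rank $n+r-3$. The differentials of the $r+1$ equations of $Y$ and $H'$ become dependent in codimension $n-3>\dim Z$, hence nowhere. So $Y$, $H'$ and $A$ are smooth along $Z$.

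Together with the $n-4$ equations of $B$ that vanish on $Z$, we have $n+r-3$ differentials. They are independent outside a curve in $Z$. The finite set $Z\cap B$ is cut on $Z$ by two general members of $|L|$, so it is reduced and avoids this curve. At these points $B$ is therefore smooth, crosses $Z$, and is transversal to $A$.

The curve $M$ misses $Z$, because three of its equations are general members of $|L|$. It meets $B$ transversally inside $F$, in a nonempty set. General curves $S_i$ miss one another and any given subvarieties of codimension ≥ 2.

**Finiteness.** Pairs of distinct points of $W\setminus Z$ with the same image in $Q$ form a variety of dimension $q+18$. Lying on $Y$ imposes $2r$ conditions on such a pair, and $q+18-2r=2n-q<0$. So $Y\setminus Z\to Q$ is injective. As $Z\to E\times Q$ is finite, so is $Y\to E\times Q$. This proves (a) and (b).

**The curves $S_i$.** Write $H^1(W;\mathbb Z)=\mathbb Z^{q+1}\otimes\Lambda$, where $\Lambda=H^1(E;\mathbb Z)$. Let $\sigma$ be the intersection form of $\Lambda$, and let $\nu$ be a rational positive definite form on $\Lambda$ invariant under the complex structure.

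The rational alternating forms on $H^1(W)$ invariant under the complex structure are the sums $s\otimes\sigma+a\otimes\nu$, with $s$ symmetric and $a$ antisymmetric. By the Hodge index theorem on $Y$, they are spanned by the forms $b$ of the curves $Y\cdot N\cdot L^{n-2}$, with $N$ very ample on $W$. Conjugating $N$ changes the sign of $a$.

Choose real bundles $N_1,\dots,N_{s-2}$ whose forms span the subspace $a=0$, and a conjugate pair $N_{s-1},N_s$ with $a\ne0$. Replace $N_i$ by $N_i\otimes\iota^*N_i$ to make it invariant under $\iota$. Then pass to powers, so that the numbers $K_Y\cdot S_i$ are distinct except for the last two.

An automorphism as in (c) fixes every form with $a=0$. It therefore commutes with all symmetric matrices acting on the first tensor factor, and so it equals $1\otimes g_0$ with $\det g_0=1$. It preserves $b_{s-1}-b_s$ up to sign, so $g_0$ preserves $\nu$. The only rotations of the lattice $\Lambda$ are $\pm1$. Hence $g_0=\pm1$, and the last two curves are not interchanged. ∎
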